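\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,enumitem,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\RF}{\mathsf{RF}}
\DeclareMathOperator{\opt}{\mathsf{opt}}
\DeclareMathOperator{\conv}{\mathsf{conv}}

\title{Worst-case complexity of the Random-Facet rule}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Random-Facet pivot rule of Kalai and of Matou\v{s}ek, Sharir and Welzl solves every linear program in a subexponential expected number of pivots. We prove that their upper bound is attained by linear programs, up to a constant factor in the exponent. For instance, on $d$-dimensional polytopes the worst case is $2^{\Theta(\sqrt{d\log d})}$ with $2d$ facets, and $2^{\Theta(d)}$ with $d^2$ facets. The programs are built explicitly, by symbolic perturbation of a degenerate program over a field of Hahn series. This closes the gap left by Friedmann, Hansen and Zwick, whose lower bound has a cube root in the exponent.
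\end{abstract}

\maketitle

\section{Introduction}

A $d$-dimensional polytope is \emph{simple} if each of its vertices lies on exactly $d$ facets, and a linear function is \emph{generic} on it if it is non-constant along every edge. The simplex method minimizes such a function by a sequence of \emph{pivots}, each of which moves from a vertex to a better adjacent one. The \emph{Random-Facet} rule selects the pivots recursively. It picks one of the facets through the current vertex uniformly at random, and finds the best vertex of this facet by a recursive call. If that vertex is not optimal in the whole polytope, the rule pivots along the only edge which leaves the facet there, and starts again with fresh random choices. We denote by $\RF(d,n)$ the maximum of the expected number of pivots, over all simple $d$-dimensional polytopes with at most $n$ facets, all generic linear functions and all initial vertices.

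This rule is due to Kalai~\cite{Kal92,Kal97} and, in dual form, to Matou\v{s}ek, Sharir and Welzl~\cite{MSW96}. Their work gave the first subexponential bounds for the simplex method, and was later applied to stochastic games~\cite{Lud95}. Write $k:=n-d$, and let $\log$ be the binary logarithm. The analysis of~\cite{MSW96}, quoted for the primal rule in~\cite{HZ15}, yields
\begin{equation}\label{EqUpper}
\RF(d,n)\leq 2^{O\left(\sqrt{k\log(2d/\sqrt{k})}\,+\,\log n\right)}\qquad\text{for } 1\leq k\leq d^2 .
\end{equation}

It has been open since then whether linear programs can be that hard for the rule. The proof of~\eqref{EqUpper} uses very little geometry, and Matou\v{s}ek~\cite{Mat94} showed that the bound is close to tight for the abstract problems to which this proof applies. However, G\"artner~\cite{Gar02} proved that those of Matou\v{s}ek's cubes which come from linear programs are solved in $O(d^2)$ expected pivots. Our main result is that linear programs do attain the bound.

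\begin{theorem}\label{ThMain}
There exist positive constants $c$, $C$ and $k_0$ such that, for all positive integers $d$ and $k\geq k_0$ satisfying $\log d\leq k\leq d^2$,
\[
2^{\,c\sqrt{k\log(2d/\sqrt{k})}}\;\leq\;\RF(d,d+k)\;\leq\;2^{\,C\sqrt{k\log(2d/\sqrt{k})}} .
\]
The lower bound is achieved by linear programs with rational data.
\end{theorem}

In particular,
\[
\RF(d,2d)=2^{\Theta(\sqrt{d\log d})}\qquad\text{and}\qquad \RF(d,d^2)=2^{\Theta(d)} .
\]
The algorithm of~\cite{MSW96} is the same rule read on the dual program, see~\cite{Gol95} and~\cite[Section~2]{FHZ14}. Hence, on non-degenerate programs with $k$ variables and $n$ inequalities, where $2k\leq n\leq 2^k$, its worst-case expected number of basis changes is $2^{\Theta(\sqrt{k\log n})}$.

The closest earlier results are those of Friedmann, Hansen and Zwick. A lower bound of $2^{\tilde\Omega(\sqrt n)}$ for programs with $n$ inequalities, where $\tilde\Omega$ hides logarithmic factors, was announced in~\cite{FHZ11}. Its proof turned out to apply only to a variant of the rule which reuses a single random permutation. For Random-Facet itself the corrected bound is $2^{\tilde\Omega(n^{1/3})}$, see~\cite{Han12,FHZ14}, and to our knowledge it had not been improved. In the other direction, the rule needs only $2^{O(\sqrt d)}$ expected pivots on combinatorial cubes~\cite{Gar02}, and Zwick~\cite{Zwi26} recently sharpened its analysis for games by using their product structure. Hansen and Zwick~\cite{HZ15} designed a modified rule which needs $2^{O(\sqrt d)}$ expected pivots whenever $n=O(d)$. By Theorem~\ref{ThMain}, no analysis of the original rule can give this bound.

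Section~\ref{SecPrelim} fixes the notation for the rule and for the field in which we work. In Section~\ref{SecProgram} we construct a program made of a sequence of stages, and determine its optimum on certain faces. The decisive property is that the facets of a stage pass through these optima only when the rule is about to need them, so that the rule does not fix them too early. In Section~\ref{SecHahn} we make the program generic and show that each stage multiplies the expected number of pivots by a constant. Section~\ref{SecReal} returns to the real numbers and chooses the parameters.

The perturbation scheme is presented in the setting of Allamigeon and Katz~\cite[Section~5]{AK17}, who used a similar one to lift tropical polytopes. One works over Hahn series with a lexicographically ordered value group, applies a first-order perturbation dictated by the geometry and a second-order one which only provides genericity, and finally replaces the infinitesimals by real numbers. Protecting a variable from the rule by duplicating it is an idea of~\cite{FHZ11,FHZ14}. Our use of parities is inspired by~\cite{Mat94}, and the evaluation of a circuit by a linear program goes back to~\cite{DLR79}.

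\section{Preliminaries}\label{SecPrelim}

We write $[m]$ for $\{1,\dots,m\}$. The basic theory of polytopes and linear programming is valid over every ordered field, and so the Random-Facet rule makes sense over any such field.

\subsection{Calls of the Random-Facet rule}\label{SubCalls}

Consider a $d$-dimensional polytope defined by inequalities in $d$ variables, together with a generic linear function to be minimized. Let $N(v)$ be the set of inequalities which are tight at the vertex $v$, and assume that $|N(v)|=d$ for all $v$. If $Z\subset N(v)$, we denote by $\opt(Z)$ the optimal vertex of the face on which all the inequalities of $Z$ are tight.

A \emph{call} is a pair $(Z,v)$ with $Z\subset N(v)$. It returns $\opt(Z)$, and is executed as follows (this is the rule of~\cite[Section~2]{FHZ14}).
\begin{enumerate}[label=(\roman*)]
\item If $Z=N(v)$, return $v$.
\item Otherwise pick $f\in N(v)\setminus Z$ uniformly at random, and let $v'$ be the result of the call $(Z\cup\{f\},v)$.
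\item If $v'=\opt(Z)$, return $v'$. Otherwise pivot to the neighbor $v''$ of $v'$ at which $f$ is not tight, and return the result of the call $(Z,v'')$.
\end{enumerate}
In the last step, $N(v'')$ is obtained from $N(v')$ by replacing $f$ with one other inequality. We denote by $E(Z,v)$ the expected number of pivots of the call $(Z,v)$.

It is convenient to make all the choices of step~(ii) at once. Give every inequality $g$ of the system an independent \emph{label} $\theta_g$, uniform in $[0,1]$. For $f\in N(v)\setminus Z$, set
\[
Z_f:=Z\cup\{g\in N(v)\setminus Z\mid \theta_g<\theta_f\} .
\]
If $\opt(Z_f\cup\{f\})\neq\opt(Z_f)$, let $v_f$ be the neighbor of $\opt(Z_f\cup\{f\})$ at which $f$ is not tight. We then say that $(Z_f,v_f)$ is a \emph{child} of $(Z,v)$.

\begin{lemma}\label{LemChildren}
The number $E(Z,v)$ is the expectation, over the labels, of the sum of $1+E(Z_f,v_f)$ over all the children of $(Z,v)$.
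\end{lemma}

\begin{proof}
The nested calls made in step~(ii) all have the same vertex $v$, and they add the elements of $N(v)\setminus Z$ to $Z$ in a uniformly random order. We may take this to be the order of the labels. The inequality $f$ is then picked by the call $(Z_f,v)$. This call performs a pivot, followed by the call $(Z_f,v_f)$, exactly when $\opt(Z_f\cup\{f\})\neq\opt(Z_f)$. The calls $(Z_f,v_f)$ use fresh random choices, whence the formula.
\end{proof}

\subsection{Hahn series and infinitesimals}

Let $\K$ be the field of real Hahn series with value group $\R^3$, ordered lexicographically. Its elements are the formal sums $\sum_\alpha c_\alpha X^\alpha$ with well-ordered support, and such a sum is positive when its coefficient of least exponent is positive. We set
\[
t:=X^{(0,0,1)},\qquad \eps:=X^{(0,1,0)},\qquad \eta:=X^{(1,0,0)} .
\]
An element of $\K$ is \emph{infinitesimal over} a subfield if its absolute value is less than every positive element of the subfield. Thus $t$, $\eps$ and $\eta$ are positive, and they are infinitesimal over $\Q$, $\Q(t)$ and $\Q(t,\eps)$ respectively.

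\begin{remark}\label{RemLex}
Suppose that a polytope and a linear function $\Phi$ are defined over a subfield of $\K$, and that the values of a linear function $\Psi$ at the vertices are infinitesimal over this subfield. Comparing the values at the vertices, we see that the minimizers of $\Phi+\Psi$ are obtained by first minimizing $\Phi$, and then minimizing $\Psi$ on the resulting face.
\end{remark}

\section{Properties of a degenerate program}\label{SecProgram}

Until the end of Section~\ref{SecHahn}, we fix integers $\lambda\geq100$ and $L\geq1$, and set $q:=\lambda L$. The elements of $[q]$ are called \emph{stages}. They are divided into $L$ \emph{blocks}, the block $b\in[L]$ consisting of the stages $(b-1)\lambda+1,\dots,b\lambda$.

\subsection{The polytope}

We define a polytope $\PP$ over $\Q(t)$. Each of its inequalities is declared either \emph{soft} or \emph{hard}. The soft ones will be duplicated in Section~\ref{SecHahn}, so that the rule is unlikely to fix them.

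Each stage $\ell$ has one hundred variables $x_{\ell,a}$, $a\in[100]$, called \emph{switches}, and two variables $p_{\ell,2}$ and $p_{\ell,4}$, called \emph{detectors}. Write $\sigma_\ell:=\sum_a x_{\ell,a}$ and $\sigma_0:=0$. For $\ell\in[q]$, $r\in\{2,4\}$ and $a\in[100]$, we impose the soft inequalities
\begin{gather}
p_{\ell,r}\geq\sigma_{\ell-1}-r,\qquad p_{\ell,r}\geq r-\tfrac12-\sigma_{\ell-1},\label{EqDetector}\\
x_{\ell,a}\geq0,\qquad x_{\ell,a}\geq3-8p_{\ell,2},\qquad x_{\ell,a}\geq3-8p_{\ell,4},\label{EqSwitch}
\end{gather}
and the hard inequalities $p_{\ell,r}\leq300$.

With each stage $\ell$ we also associate a point and an affine function of the plane, namely
\[
u^\ell:=(t^{2\ell},t^\ell),\qquad h_\ell(y,z):=2-2t^{-\ell}z+t^{-2\ell}y .
\]
They satisfy
\begin{equation}\label{EqValues}
h_\ell(0,0)=2,\qquad h_\ell(1,0)=2+t^{-2\ell},\qquad h_\ell(u^j)=1+(1-t^{j-\ell})^2 .
\end{equation}
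For $b\in[L]$, consider the polygon
\[
\Pi_b:=\conv\bigl(\{(0,0),(1,0)\}\cup\{u^\ell\mid \ell\text{ is a stage of the block }b\}\bigr) .
\]
If $\ell$ is a stage of the block $b$, the following properties are immediate from the definitions and~\eqref{EqValues}:
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $h_\ell\geq1$ on $\Pi_b$, with equality only at $u^\ell$;
\item\label{P2} $h_\ell(u^j)>3$ for all $j<\ell$;
\item\label{P3} $y\geq0$ and $z\geq0$ on $\Pi_b$, and $y$ vanishes only at the origin.
\end{enumerate}
In particular, the $\lambda+2$ generating points of $\Pi_b$ are vertices, and the segment from $(0,0)$ to $(1,0)$ is a side.

A \emph{token} is a triple $\beta=(b,a,i)\in[L]\times[100]\times[2\lambda]$. It carries two variables $(y_\beta,z_\beta)$, its \emph{position}, which we constrain to lie in $\Pi_b$. This amounts to $\lambda+2$ inequalities with coefficients in $\Q[t]$, called the \emph{sides} of $\beta$. The two sides through the origin are soft, and the others are hard. Finally, for each token $\beta=(b,a,i)$ and each stage $\ell$ of the block $b$, we impose the hard inequality
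\begin{equation}\label{EqSensor}
x_{\ell,a}\leq h_\ell(y_\beta,z_\beta) .
\end{equation}
We call it the \emph{sensor} $(\ell,\beta)$. We say that it has stage $\ell$, and that it \emph{uses} the switch $x_{\ell,a}$ and the token $\beta$. Every switch is used by $2\lambda$ sensors, and distinct sensors of the same stage use distinct tokens.

This completes the definition of $\PP$. It is bounded, since the positions, the switches and the detectors are all bounded. There are $200q$ tokens, and so $\PP$ is described by
\begin{equation}\label{EqCount}
502q\text{ variables},\qquad 704q\text{ soft inequalities},\qquad (400\lambda+2)q\text{ hard inequalities}.
\end{equation}

List the detectors and the switches as $\xi_1,\dots,\xi_{102q}$, stage by stage, the detectors of a stage coming before its switches. The unperturbed objective function and its first-order perturbation are respectively
\[
\Phi_0:=\sum_{j=1}^{102q}t^j\xi_j\qquad\text{and}\qquad\Phi:=\Phi_0+\eps\sum_\beta y_\beta .
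\]

\subsection{Patterns and optimal vertices}

Let $\ell\in[q-1]$. A \emph{pattern of depth} $\ell$ is a set $T$ of sensors of stage at most $\ell$ such that:
\begin{enumerate}[label=(\roman*)]
\item no two sensors of $T$ use the same switch or the same token;
\item $T$ has one or three sensors of each stage $j<\ell$, and between one and four sensors of stage $\ell$.
\end{enumerate}
The pattern is \emph{odd} or \emph{even} according to its number of sensors of stage $\ell$. We denote by $\overline T$ the set obtained by adding to $T$, for each $(j,\beta)\in T$, the hard sides of $\beta$ through $u^j$. There are at most two such sides for each sensor. We denote by $A(T)$ the set of sensors of stage $\ell+1$ whose token is not used by $T$.

\begin{remark}\label{RemMany}
Each switch $x_{\ell+1,a}$ is used by at least $\lambda$ sensors of $A(T)$. Indeed, let $b$ be the block of $\ell+1$. A sensor which uses a token $(b,a,i)$ also uses one of the $\lambda$ switches $x_{j,a}$ of this block. Hence $T$ uses at most $\lambda$ of these $2\lambda$ tokens.
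\end{remark}

With a pattern $T$ of depth $\ell$ we associate a point $w(T)$, as follows.
\begin{itemize}
\item For $(j,\beta)\in T$, the switch of this sensor has value $1$, and $\beta$ has position $u^j$.
\item If $T$ is even, the switches of stage $\ell+1$ have value $3$, and the tokens used by $A(T)$ have position $(t^{2\ell+2},0)$.
\item The remaining switches have value $0$, and the remaining tokens are at the origin.
\item Each detector is equal to the larger of its two lower bounds in~\eqref{EqDetector}.
\end{itemize}

\begin{lemma}\label{LemTight}
The point $w(T)$ belongs to $\PP$, and the number of inequalities which are tight at it equals the number of variables. The set of tight hard inequalities is $\overline T$ if $T$ is odd, and $\overline T\cup A(T)$ if $T$ is even.
\end{lemma}

\begin{proof}
We start with the detectors. At $w(T)$, each $\sigma_{j-1}$ is an integer between $0$ and $300$. Thus exactly one of the two lower bounds of $p_{j,r}$ is tight, and $p_{j,r}<300$. Moreover $p_{j,r}=0$ if $\sigma_{j-1}=r$, and $p_{j,r}\geq\frac12$ otherwise.

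For $j\leq\ell$, the sum $\sigma_j$ is the number of sensors of stage $j$ in $T$, and for $j>\ell$ it is $0$ or $300$. Hence $\sigma_{j-1}\in\{2,4\}$ if, and only if, $T$ is even and $j=\ell+1$. In this case, one of the three lower bounds of $x_{j,a}$ in~\eqref{EqSwitch} is $3$ and the other two are smaller. In every other case, one of them is $0$ and the other two are negative. So the inequalities~\eqref{EqSwitch} hold. None of them is tight for a switch used by $T$, and exactly one is tight for any other switch.

Each token lies in its polygon. If $T$ is even, the tokens used by $A(T)$ lie in the relative interior of the soft side $z\geq0$. Every other token is at a vertex, and so has two tight sides. The tight hard sides are precisely those of $\overline T$.

Finally, consider a sensor $(j,\beta)$. If its switch has value $0$, the sensor holds strictly by~\ref{P1}. If its switch has value $1$, it holds by~\ref{P1}, and it is tight exactly when $\beta$ is at $u^j$, that is, when $(j,\beta)\in T$. If its switch has value $3$, then $T$ is even and $j=\ell+1$. Either $\beta$ is used by $T$, and the sensor holds strictly by~\ref{P2}, or the sensor belongs to $A(T)$, and it is tight because $h_j(t^{2j},0)=3$.

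To count the tight inequalities, assign each sensor of $T$ to its switch and, if $T$ is even, each sensor of $A(T)$ to its token. We obtain one for each detector, one for each switch, and two for each token.
\end{proof}

For a set $H$ of hard inequalities, let $\FF(H)$ be the face of $\PP$ on which they are all tight.

\begin{proposition}\label{PropOptimum}
If $T$ is a pattern and $T\subset H\subset\overline T$, then $w(T)$ is the unique minimizer of $\Phi$ on $\FF(H)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{LemTight}, we have $w(T)\in\FF(H)$. On this face, every switch used by $T$ is at least $1$, by~\ref{P1} and the equality in~\eqref{EqSensor}. Every other switch, and every detector, has a lower bound in~\eqref{EqDetector} or~\eqref{EqSwitch} which is tight at $w(T)$. Thus, for each $j\in[102q]$, there is a function
\[
s_j=\xi_j-\alpha_j(\xi_1,\dots,\xi_{j-1}),
\]
where $\alpha_j$ is affine with rational coefficients, which is non-negative on $\FF(H)$ and vanishes at $w(T)$. Inverting this triangular system gives $\xi_j-\xi_j(w(T))=s_j+\sum_{i<j}\gamma_{ji}s_i$ with $\gamma_{ji}\in\Q$. Therefore
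\[
\Phi_0-\Phi_0(w(T))=\sum_i\Bigl(t^i+\sum_{j>i}\gamma_{ji}t^j\Bigr)s_i .
\]
The coefficient of each $s_i$ is positive, as $t$ is infinitesimal over $\Q$. Hence the minimizers of $\Phi_0$ on $\FF(H)$ are the points of this face which have the same switches and detectors as $w(T)$.

By Remark~\ref{RemLex}, it remains to minimize $\sum_\beta y_\beta$ over these points. If $(j,\beta)\in T$, then $h_j(y_\beta,z_\beta)=1$, and so $\beta$ is at $u^j$ by~\ref{P1}. If $T$ is even of depth $\ell$ and $\beta$ is used by $A(T)$, the sensor $(\ell+1,\beta)$ reads
\[
y_\beta\geq t^{2\ell+2}+2t^{\ell+1}z_\beta .
\]
Since $z_\beta\geq0$, we get $y_\beta\geq t^{2\ell+2}$, with equality only at the position $(t^{2\ell+2},0)$. For any other token, \ref{P3} gives $y_\beta\geq0$, with equality only at the origin. So the minimum is attained only at $w(T)$.
\end{proof}

\begin{example}\label{ExStart}
Let $f_1$ and $f_2$ be two sensors of stage $1$ which use different switches. On $\FF(\{f_1,f_2\})$ the optimum has $\sigma_1=2$, and $200\lambda-2$ sensors of stage $2$ are tight at it. On $\FF(\{f_1\})$ the optimum has $\sigma_1=1$, and none of them is tight. Thus, after leaving the facet of $f_2$, a simplex method still has to leave the facets of all these sensors.
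\end{example}

\section{Proof of the theorem over the Hahn series field}\label{SecHahn}

For each soft inequality $g\geq0$, choose an integer $M_g\geq3^{L+3}$. Introduce new variables $s_{g,2},\dots,s_{g,M_g}$, and replace $g\geq0$ by the $M_g$ inequalities
\[
g-s_{g,2}-\dots-s_{g,M_g}\geq0,\qquad s_{g,2}\geq0,\qquad\dots,\qquad s_{g,M_g}\geq0 ,
\]
which we call the \emph{copies} of $g$. This is an iterated wedge in the sense of~\cite{KW67}. A point of the resulting polytope $\hat\PP$ consists of a point of $\PP$ and, for each soft inequality, a distribution of its slack among its copies. By~\eqref{EqCount}, the number of variables is
\begin{equation}\label{EqDim}
D:=502q+\sum_g(M_g-1) ,
\end{equation}
and the number of inequalities is $D+(400\lambda+204)q\leq D+500\lambda q$.

We now make the second-order perturbation, which is the classical lexicographic one~\cite{DOW55}. List the inequalities of $\hat\PP$ as $g_1\geq0$, $g_2\geq0$, \dots, and its variables as $\zeta_1,\dots,\zeta_D$. Define
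\[
\tilde\PP:=\{\zeta\in\K^D\mid g_i(\zeta)+\eta^i\geq0\text{ for all }i\},\qquad\tilde\Phi:=\Phi+\sum_{j=1}^D\eta^j\zeta_j .
\]
The inequalities of $\tilde\PP$ keep the names of the corresponding inequalities of $\hat\PP$. From now on, the notation of Section~\ref{SubCalls} refers to $\tilde\PP$ and $\tilde\Phi$, as the next lemma permits.

\begin{lemma}\label{LemGeneric}
The set $\tilde\PP$ is a $D$-dimensional polytope, exactly $D$ inequalities are tight at each of its vertices, and $\tilde\Phi$ is generic on it.
\end{lemma}

\begin{proof}
The set $\tilde\PP$ has the same recession cone as $\hat\PP$, and the points of $\hat\PP$ satisfy all its inequalities strictly. So it is bounded and full-dimensional.

Suppose that more than $D$ inequalities are tight at some point. Their linear parts are linearly dependent over $\Q(t)$, so some non-trivial combination $\sum_i\gamma_ig_i$ of them, with $\gamma_i\in\Q(t)$, is a constant $\gamma_0\in\Q(t)$. Then $\gamma_0+\sum_i\gamma_i\eta^i=0$. This is impossible because $\eta$ is transcendental over $\Q(t,\eps)$. For the same reason, $\tilde\Phi$ does not vanish on any non-zero vector of $\Q(t)^D$, and every edge is parallel to such a vector.
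\end{proof}

The perturbation preserves the information of Lemma~\ref{LemTight}, as long as no soft inequality has all its copies fixed.

\begin{proposition}\label{PropPerturbed}
Let $T$ be a pattern, and let $Z$ be a set of inequalities of $\tilde\PP$. Assume that the set $H$ of hard inequalities of $Z$ satisfies $T\subset H\subset\overline T$, and that each soft inequality has a copy outside $Z$. Then $Z$ defines a non-empty face of $\tilde\PP$. The set of hard inequalities tight at $\opt(Z)$ is $\overline T$ if $T$ is odd, and $\overline T\cup A(T)$ if $T$ is even.
\end{proposition}

\begin{proof}
Let $\hat\FF$ be the face of $\hat\PP$ defined by $Z$. It projects onto $\FF(H)$, because the slack of each soft inequality can be placed on a copy outside $Z$. By Proposition~\ref{PropOptimum}, the minimizers of $\Phi$ on $\hat\FF$ form the fiber of $\hat\FF$ over $w(T)$. This fiber is a product of simplices. At each of its vertices, the slack of every non-tight soft inequality is placed on a single copy. By Lemma~\ref{LemTight} and~\eqref{EqDim}, exactly $D$ inequalities are tight at such a vertex.

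By Remark~\ref{RemLex}, the minimum of $\tilde\Phi$ on $\hat\FF$ is attained at one of these vertices, say $\hat v$. Let $N\supset Z$ be the set of the $D$ inequalities tight at $\hat v$. Their linear parts form a basis, so $\tilde\Phi=\tilde\Phi(\hat v)+\sum_{g\in N}r_g\,g$ for some $r_g\in\K$. For $g\in N\setminus Z$, relaxing $g$ alone gives an edge of $\hat\FF$, and so $r_g\geq0$.

Let $\tilde v$ be the point at which the perturbed inequalities of $N$ are tight. The coordinates of $\tilde v-\hat v$ are infinitesimal over $\Q(t)$, while the slacks at $\hat v$ of the inequalities outside $N$ are positive elements of $\Q(t)$. Hence $\tilde v$ is a vertex of $\tilde\PP$, with $N(\tilde v)=N$. Since $r_g\geq0$ for $g\in N\setminus Z$, we have $\tilde v=\opt(Z)$. The hard inequalities of $N$ are those which are tight at $w(T)$, and they are given by Lemma~\ref{LemTight}.
\end{proof}

We say that a call $(Z,v)$ is \emph{good of depth} $\ell\in[q-1]$ if there exist an odd pattern $T$ of depth $\ell$, a set $A\subset A(T)$, and a set $S$ of at most three hard inequalities, such that:
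\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} $Z$ contains $T$, and every hard inequality of $Z$ belongs to $\overline T$;
\item\label{G2} $N(v)$ contains $A$, and every hard inequality of $N(v)$ belongs to $\overline T\cup A\cup S$;
\item\label{G3} each switch of stage $\ell+1$ is used by at least $\lambda$ sensors of $A$.
\end{enumerate}

\begin{lemma}\label{LemBranch}
Let $(Z,v)$ be a good call of depth $\ell\leq q-2$. There is an event $\mathcal E$ of probability at least $4/5$, depending only on the labels of the hard inequalities, with the following property. If $\mathcal E$ occurs, and each soft inequality has a copy outside $Z$ with label greater than $1/\lambda$, then $(Z,v)$ has two children which are good of depth $\ell+1$.
\end{lemma}

\begin{proof}
Take $T$, $A$ and $S$ as in the definition. The set $A$ is disjoint from $\overline T$, so $A\subset N(v)\setminus Z$. By~\ref{G3}, we have $|A|\geq100\lambda$. Let $f_1,\dots,f_4$ be the four elements of $A$ with the smallest labels, in increasing order. We define $\mathcal E$ as the event that these four sensors use distinct switches, that $\theta_{f_4}\leq1/\lambda$, and that all the labels of $S$ are greater than $1/\lambda$.

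For given $i<j$, the sensors $f_i$ and $f_j$ use the same switch with probability at most $(2\lambda-1)/(|A|-1)\leq1/50$. The mean of $\theta_{f_4}$ is $4/(|A|+1)$, so by Markov's inequality $\theta_{f_4}>1/\lambda$ has probability at most $1/25$. Consequently, $\mathcal E$ fails with probability at most
\[
\frac6{50}+\frac1{25}+\frac3\lambda<\frac15 .
\]

Suppose now that $\mathcal E$ and the condition on the copies hold, and let $r\in\{2,4\}$. Set $f:=f_r$ and
\[
T':=T\cup\{f_1,\dots,f_{r-1}\},\qquad T'':=T'\cup\{f\} .
\]
The sensors $f_1,\dots,f_4$ use distinct switches, and distinct tokens which are not used by $T$. Hence $T'$ is an odd pattern and $T''$ is an even pattern, both of depth $\ell+1$.

The elements of $Z_f\setminus Z$ have labels less than $1/\lambda$. Thus none of them is in $S$, and each soft inequality has a copy outside $Z_f$. By~\ref{G1} and~\ref{G2}, the set of hard inequalities of $Z_f$ contains $T'$ and is contained in $\overline T\cup\{f_1,\dots,f_{r-1}\}\subset\overline{T'}$. So Proposition~\ref{PropPerturbed} applies to $Z_f$ and $T'$, and also to $Z_f\cup\{f\}$ and $T''$. The sets of hard inequalities tight at $\opt(Z_f)$ and at $\opt(Z_f\cup\{f\})$ are respectively
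\[
\overline{T'}\qquad\text{and}\qquad\overline{T''}\cup A(T'') .
\]
Only the second one contains $f$. The two vertices therefore differ, and $(Z_f,v_f)$ is a child.

The set $N(v_f)$ is obtained from $N(\opt(Z_f\cup\{f\}))$ by replacing $f$ with one inequality $g$. Let $S'$ consist of the at most two sides in $\overline{T''}\setminus\overline{T'}$, together with $g$ if it is hard. Then $(Z_f,v_f)$ satisfies~\ref{G1} and~\ref{G2} for the pattern $T'$ and the sets $A(T'')\subset A(T')$ and $S'$. It satisfies~\ref{G3} by Remark~\ref{RemMany}. The two values of $r$ provide the two children.
\end{proof}

We next account for the copies which get fixed along the recursion. Given a set $R$ of copies and an integer $j\geq0$, keep each element of $R$ independently with probability $(1-1/\lambda)^j$. Let $\pi_j(R)$ be the probability that at least one copy of every soft inequality is kept.

\begin{lemma}\label{LemGrowth}
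If $(Z,v)$ is a good call of depth $q-1-j$, and $R$ is a set of copies disjoint from $Z$, then
\[
1+E(Z,v)\geq(8/5)^j\,\pi_j(R) .
\]
\end{lemma}

\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. For $j\geq1$, let $R'$ be the random set of the elements of $R$ with label greater than $1/\lambda$, and let $\mathcal E$ be the event of Lemma~\ref{LemBranch}.

Assume that $\mathcal E$ occurs. If $R'$ contains a copy of every soft inequality, Lemma~\ref{LemBranch} provides two good children $(Z_f,v_f)$. By construction they satisfy $\theta_f\leq1/\lambda$, so $R'$ is disjoint from both sets $Z_f$. By the induction hypothesis, the sum in Lemma~\ref{LemChildren} is at least $2(8/5)^{j-1}\pi_{j-1}(R')$. If $R'$ misses all the copies of some soft inequality, this bound still holds, because then $\pi_{j-1}(R')=0$.

The event $\mathcal E$ and the set $R'$ depend on disjoint sets of labels, so they are independent. Moreover, the mean of $\pi_{j-1}(R')$ is $\pi_j(R)$. By Lemma~\ref{LemChildren},
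\[
E(Z,v)\geq\frac45\cdot2\,(8/5)^{j-1}\pi_j(R)=(8/5)^j\pi_j(R) .\qedhere
\]
\end{proof}

We obtain the following form of the lower bound.

\begin{theorem}\label{ThHahn}
Let $\lambda\geq100$, $L\geq1$ and $d\geq20000\,\lambda L\,3^L$ be integers. Over $\K$, there is a simple $d$-dimensional polytope with at most $d+500\lambda^2L$ facets, with a generic linear function and an initial vertex, on which the expected number of pivots of the Random-Facet rule is at least $(3/2)^{\lambda L}$.
\end{theorem}

\begin{proof}
If all the $M_g$ are equal to $3^{L+3}$, then $D\leq704\cdot3^{L+3}q\leq d$ by~\eqref{EqCount} and~\eqref{EqDim}. By increasing one of them, we can arrange that $D=d+1$.

Take $f_1$ and $f_2$ as in Example~\ref{ExStart}, and let $v:=\opt(\{f_1,f_2\})$. By Proposition~\ref{PropPerturbed} and Remark~\ref{RemMany}, the call $(\{f_1\},v)$ is good of depth $1$. Here $T=\{f_1\}$, $A=A(\{f_1,f_2\})$, and $S$ consists of $f_2$ and the hard sides of its token through $u^1$.

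Let $R$ be the set of all the copies. Since $(1-1/\lambda)^\lambda\geq1/3$, we have $(1-1/\lambda)^{q-2}\geq3^{-L}$. In the definition of $\pi_{q-2}(R)$, a given soft inequality thus loses all its copies with probability at most $(1-3^{-L})^{3^{L+3}}\leq e^{-27}$. These events are independent, so
\[
\pi_{q-2}(R)\geq(1-e^{-27})^{704q}\geq(0.99)^q .
\]
As $q\geq100$, Lemma~\ref{LemGrowth} gives
\[
E(\{f_1\},v)\geq(8/5)^{q-2}(0.99)^q-1\geq(3/2)^q .
\]
The call $(\{f_1\},v)$ is a run of the Random-Facet rule on the facet of $\tilde\PP$ defined by $f_1$. This facet is a simple polytope of dimension $d$, with at most $d+500\lambda q$ facets.
\end{proof}

\section{Proof of the theorem over the real numbers}\label{SecReal}

As in~\cite[Section~5]{AK17}, the infinitesimals can be replaced by real numbers because only finitely many signs matter.

\begin{lemma}\label{LemSpecialize}
Theorem~\ref{ThHahn} also holds over $\R$, with rational data.
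\end{lemma}

\begin{proof}
Form the matrix whose rows contain the coefficients and constant terms of the inequalities of $\tilde\PP$, and the coefficients of $\tilde\Phi$. Its minors belong to $\Q[t,t^{-1}][\eps][\eta]$. The sign in $\K$ of a non-zero minor is found by taking the coefficient of the least power of $\eta$, in that the coefficient of the least power of $\eps$, and in that the coefficient of the least power of $t$. So we can give a sufficiently small positive rational value first to $t$, then to $\eps$, and then to $\eta$, in such a way that all the minors keep their signs.

By Cramer's rule, these signs determine which sets of $D$ inequalities define a vertex, which inequalities are tight there, and the sign of $\tilde\Phi$ along each edge. The real polyhedron thus has the same sets $N(v)$ as $\tilde\PP$. It is bounded, since each of its vertices has $D$ neighbors, and its edges have the same orientations. The execution of a call depends only on these data, so the numbers $E(Z,v)$ are unchanged.
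\end{proof}

It only remains to choose $\lambda$ and $L$.

\begin{proof}[Proof of Theorem~\ref{ThMain}]
Set $\delta:=10^{-6}$, $k_0:=\delta^{-3}$ and $\rho:=\log(2d/\sqrt k)$. The hypotheses imply $1\leq\rho\leq k$. Since $d+k\leq2d^2$ and $\log d\leq\rho+\frac12\log k$, we have $\log(d+k)=O(\sqrt{k\rho})$. The upper bound is therefore given by~\eqref{EqUpper}.

For the lower bound, take
\[
L:=\lceil\delta^3\rho\rceil,\qquad\lambda:=\bigl\lfloor\delta\sqrt{k/L}\bigr\rfloor .
\]
Then $L\leq2\delta^3k$, and so $\delta\sqrt{k/L}\geq(2\delta)^{-1/2}>700$. It follows that $\lambda\geq100$ and $\lambda\geq\frac\delta2\sqrt{k/L}$. We also have $500\lambda^2L\leq500\delta^2k\leq k$. Finally, $\sqrt L\,3^L\leq6^L\leq6\cdot2^\rho=12d/\sqrt k$, which gives
\[
20000\,\lambda L\,3^L\leq20000\,\delta\sqrt k\,\sqrt L\,3^L\leq240000\,\delta d\leq d .
\]
By Theorem~\ref{ThHahn} and Lemma~\ref{LemSpecialize}, we conclude that $\RF(d,d+k)\geq(3/2)^{\lambda L}$, where
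\[
\lambda L\geq\frac\delta2\sqrt{kL}\geq\frac{\delta^{5/2}}2\sqrt{k\rho} .\qedhere
\]
\end{proof}

\begin{remark}
The first-order perturbation cannot be chosen arbitrarily. The function $\Phi_0$ does not determine the positions of the tokens which are not used by the pattern $T$. If $\Phi$ were replaced by $\Phi_0-\eps\sum_\beta y_\beta$, these tokens would all sit at $(1,0)$. By~\eqref{EqValues} and~\ref{P2}, no sensor of the next stage would then be tight at the optimum, and the recursion of Lemma~\ref{LemBranch} would stop.

Theorem~\ref{ThMain} determines the exponent only up to a constant factor, which we have not tried to optimize. For $k>d^2$ it gives the lower bound $2^{\Omega(d)}$ by monotonicity, and we do not claim that this is tight. The theorem concerns the rule of Section~\ref{SubCalls}, and gives no lower bound for its variants in~\cite{Kal92,HZ15}.
\end{remark}

\end{document}
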